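\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\B{\mathbb{B}}
\def\Sp{\mathbb{S}}
\def\CP{\mathbb{CP}}
\def\cC{\mathcal{C}}
\def\cF{\mathcal{F}}
\def\e{\epsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inte}{int}

\begin{document}

\title{An Exotic $\R^4$ Bounded by a Bi-Lipschitz Sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a bi-Lipschitz $3$-sphere in $\R^4$ that is topologically
standard, uniformly at all places and scales, and yet is not a quasisphere.
The domain it encloses is an exotic $\R^4$. In every other dimension $n\ge3$
a sphere with the same uniform properties is known to be a quasisphere. Thus
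metric conditions together with quantitative topological conditions cannot
characterize the quasispheres in $\R^4$. The construction rests on a
self-similar tame Cantor set that no quasisphere separates.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A \emph{quasisphere} in $\R^n$ is the image of the unit sphere under a
quasiconformal homeomorphism of $\R^n$. Ahlfors \cite{Ah} recognized the
planar ones by a two-point condition. For $n\ge 3$, Gehring \cite{Ge} and
V\"ais\"al\"a \cite{Va} proved that a topological sphere is a quasisphere
exactly when each complementary domain is quasiconformally equivalent to its
round counterpart. One would like a criterion that can be read off the set
itself, and Vellis and Wu \cite{VW} single this out as the basic open question.
They answer it for double cones over planar Jordan domains, which are
quasispheres as soon as they are linearly locally connected.

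A sphere can fail to be a quasisphere for two familiar reasons. Its metric may
admit no quasisymmetric parametrization; for $2$-spheres this is analysed by
Bonk and Kleiner \cite{BK} and Ntalampekos \cite{Nt}. Or it may be badly
placed, as a bi-Lipschitz Fox--Artin sphere is. Uniformly good placement is
expressed by a notion of Tukia and V\"ais\"al\"a. A homeomorphism between
proper subdomains of $\R^n$ is \emph{solid} if it and its inverse are uniformly
continuous in the quasihyperbolic metrics $|dx|/\dist(x,\partial\Omega)$.
Quasiconformal maps are solid. Conversely, for $n\ne4$, domains related by a
solid homeomorphism are quasiconformally equivalent \cite[\S\S6--7]{TV}.

We show that in $\R^4$ there is a third reason for failure, and that it occurs
even for bi-Lipschitz spheres.

\begin{thm}\label{thm:main}
There are a homeomorphism $h$ of $\R^4$ and a constant $L$ with the following
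properties, where $\Omega=h(\B^4)$ and $\Sigma=h(\Sp^3)$.
\begin{enumerate}
\item[(i)] $L^{-1}|x-y|\le|h(x)-h(y)|\le L|x-y|$ for all $x\in\R^4$ and
$y\in\R^4\setminus\B^4$.
\item[(ii)] The restriction $h\colon\B^4\to\Omega$ is solid.
\item[(iii)] There is no locally quasiconformal homeomorphism of $\B^4$ onto
$\Omega$.
\end{enumerate}
In particular, $\Sigma$ is not a quasisphere and $\Omega$ is an exotic $\R^4$.
Given $\e>0$, we can arrange that $h|_{\Sp^3}$ is a smooth embedding off a
Cantor set of Hausdorff dimension less than $2+\e$.
\end{thm}

By the results quoted above, (i) and (ii) force $\Sigma$ to be a quasisphere in
every dimension $n\ge3$ except four. By (i), $\Sigma$ is a bi-Lipschitz sphere
whose complementary domains are linearly locally connected and linearly locally
contractible. With (ii), both domains are uniform, and every weak tangent of
$\Sigma$ is a topologically flat hyperplane. No list of conditions preserved by
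maps satisfying (i) and (ii) can therefore characterize the quasispheres in
$\R^4$. In this sense the characterization problem has a negative answer in
dimension four. We say nothing new about other dimensions.

Donaldson and Sullivan \cite{DS} showed that homeomorphic closed $4$-manifolds
need not be quasiconformally equivalent. Exotic open subsets of $\R^4$ go back
to work of Casson, Freedman and Donaldson; see \cite{DF}. The homeomorphisms in
these examples come from Freedman's infinite construction, which gives no
control that is uniform over scales. Such control is the new feature of
Theorem \ref{thm:main}. Smoothing the quasihyperbolic density of $\Omega$ gives
at once the following.

\begin{cor}
There is a complete Riemannian $4$-manifold of bounded geometry that is
homeomorphic to hyperbolic $4$-space by a map uniformly continuous in both
directions, but is neither diffeomorphic nor quasiconformally equivalent to it.
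\end{cor}

The sphere is drawn through part of a Cantor set. Here \emph{self-similar}
means generated by a finite graph-directed system of similarities with disjoint
images.

\begin{thm}\label{thm:cantor}
For every $\e>0$ there is a self-similar Cantor set $\cC\subset\R^4$ of
Hausdorff dimension less than $2+\e$ which is topologically tame, but is not
separated by any quasisphere disjoint from it.
\end{thm}

The quasi-self-similar Cantor sets in $\R^4$ of Pankka and Wu \cite{PW} are, by
contrast, topologically wild.

The set $\cC$ is the intersection of finite unions of disjoint pieces. At each
stage the complement of the pieces is symplectic with convex boundary. Capping
off the boundary gives a closed symplectic manifold, and a separating
quasisphere would split that manifold as a connected sum, which gauge theory
forbids. The main work is to cut a piece into smaller ones, with shapes from a
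fixed finite list, while keeping the complement symplectic.

Several ingredients are borrowed. Convex symplectic manifolds with disconnected
boundary are due to McDuff \cite{Mc}. Lemma \ref{lem:torus} combines circle
bundles like hers with handles like those of Gay \cite{Ga} and Wendl
\cite{We}. We also use the handle of Avdek \cite{Av} and Klukas \cite{Kl},
Gompf's method of making handles Stein by adding kinks \cite{Go}, and the
colouring argument of Carleson \cite{Ca} and of \cite{TV}. Reaching a Cantor
set with a tree of feelers is the classical device of Antoine and Alexander.

Section \ref{sec:cut} contains the cutting procedure, and Section
\ref{sec:bounded} restores bounded geometry after it. The Cantor set is built
in Section \ref{sec:cantor}, and the gauge theory is in Section
\ref{sec:gauge}. Both theorems are deduced in Section \ref{sec:sphere}.

\section{Preliminaries}\label{sec:prelim}

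We write $\Sp^4=\R^4\cup\{\infty\}$, and $B(x,r)$ for open balls.

\begin{thm}[Gehring \cite{Ge}]\label{thm:schoenflies}
If $\Phi\colon\B^4\to\Sp^4$ is a locally quasiconformal embedding and $0<r<1$,
then $\Phi|_{\overline B(0,r)}$ extends to a quasiconformal homeomorphism of
$\Sp^4$.
\end{thm}

\begin{thm}[Quinn {\cite[\S9.3]{FQ}}, Brown \cite{Br}]\label{thm:quinn}
Let $\Sigma\subset\Sp^4$ be a topological $3$-sphere. Suppose that every
neighbourhood $V$ of a point of $\Sigma$ contains a neighbourhood $V'$ of that
point such that loops in $V'\setminus\Sigma$ contract in $V\setminus\Sigma$.
Then the closures of both complementary domains are topological balls.
\end{thm}

\subsection{Contact topology}
Contact structures are positive and co-oriented. A \emph{strong cobordism} from
$(Y,\xi)$ to $(Y',\xi')$ is a compact symplectic $4$-manifold with concave
contact boundary $(Y,\xi)$ and convex contact boundary $(Y',\xi')$. It need not
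be exact. Strong cobordisms can be stacked after scaling their forms. We refer
to \cite{Gei} for Gray's stability theorem, Weinstein handles and neighbourhood
theorems. We also need the following facts.

\begin{enumerate}
\item[(C1)] \cite{Gi1} A closed oriented surface $S$ in a contact $3$-manifold
can be perturbed to be convex. Its dividing set $\Gamma$ then splits it into
$R_+$ and $R_-$, and $\langle e(\xi),S\rangle=\chi(R_+)-\chi(R_-)$. Up to
isotopy of $S$, the germ of $\xi$ along $S$ is determined by this splitting.

\item[(C2)] \cite{El1} A plane field on a compact $3$-manifold that is contact
near the boundary is homotopic, relative to the boundary, to a contact
structure. On a closed connected $3$-manifold, homotopic overtwisted structures
are isotopic.

\item[(C3)] \cite[Theorem 1.1 and \S3]{HKM} Let $W$ be a compact connected
contact $3$-manifold with nonempty convex boundary. To \emph{drill} an arc with
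endpoints on the dividing set means to remove a tube around it and continue the
dividing set along the tube by two arcs. Finitely many drillings turn $W$ into
a product $R\times[0,1]$ with dividing set $\partial R\times\{1/2\}$. Any
properly embedded arc in $R\times\{1/2\}$ can then be drilled so that the
result is again a product.

\item[(C4)] \cite[Th\'eor\`eme 1.1]{Gi2} An oriented circle bundle over a
closed oriented surface of genus $g\ge1$, with Euler number at most $2g-2$,
carries a contact structure transverse to the fibres. This is also due to Sato
and Tsuboi.

\item[(C5)] \cite[Proposition 4.1]{El2} Let $(Y',\xi')$ be a positively
oriented boundary component of a symplectic $4$-manifold. If $\omega|_{\xi'}>0$
and $\omega|_{Y'}$ is exact, then $\omega$ can be changed near $Y'$ so that
$(Y',\xi')$ is a convex contact boundary.

\item[(C6)] \cite{DGS} A \emph{$(\pm1)$-handle} is a $2$-handle attached along
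a Legendrian knot with framing $\pm1$ relative to the contact framing. The new
boundary has a natural contact structure, and the $(-1)$-handles are the
Weinstein $2$-handles. Read backwards, with orientation reversed, a
$(+1)$-handle is a $(-1)$-handle. The almost complex structure extends over a
$(+1)$-handle minus a point. A Weinstein $1$-handle cancelled by a
$(+1)$-handle changes the boundary by connected sum with an overtwisted sphere
$(\Sp^3,\xi_-)$, which shifts the $3$-dimensional homotopy invariant by one.
\end{enumerate}

\subsection{Donaldson polynomials}
Our reference for gauge theory is \cite{DK}.

\begin{thm}[Sivek {\cite[Theorem 1.1]{Si}}]\label{thm:sivek}
Let $M$ be a closed simply connected symplectic $4$-manifold with $b^+>1$ that
contains an embedded surface of genus $2$ and self-intersection $2$. Then for
every $w\in H^2(M;\Z)$ the Donaldson polynomial $D^w_M$ on $H_2(M)$ is nonzero
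in some degree.
\end{thm}

To pass from Sivek's formulation to this one, note that the surface makes $M$
of simple type \cite[Theorem 8.1]{KM}. We may assume that the symplectic class
is integral, with Poincar\'e dual $a$. Sivek shows that the Donaldson series
$\mathcal D(t)=\mathcal D_M^w(ta)$ is nonzero. By \cite[Theorem 1.7]{KM} it is
$e^{t^2a\cdot a/2}$ times a finite sum of exponentials. If all $D^w_M(a^d)$
vanished, only one residue class of exponents modulo $4$ would occur in
$\mathcal D$. Then $|\mathcal D(it)|=|\mathcal D(t)|$, which is impossible
since $a\cdot a>0$.

\subsection{States}
Let $X\subset\R^4$ be a compact smooth $4$-dimensional submanifold, possibly
disconnected. We always orient $\partial X$ as the boundary of the
\emph{complement} of $X$.

Identify $\CP^1\subset\CP^N$, $N\ge2$, with the sphere of positive orthogonal
complex structures on $\R^4$, or equivalently of unit self-dual $2$-forms. The
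\emph{Gauss map} of a positive symplectic form $\omega$ is its normalized
self-dual part. The Gauss map of a contact structure $\xi$ on $\partial X$
assigns to each point the complex structure for which $\xi$ is a positively
oriented complex line. Where $\omega|_\xi>0$ the two maps are canonically
homotopic, because the forms with $\omega^2>0$ and $\omega|_\xi>0$ form a
contractible set. The classes $c_1(\omega)$ and $e(\xi)$ are the pull-backs of
$2u$, for a generator $u$ of $H^2(\CP^N)$. Recall that $\pi_3(\CP^N)=0$.

A \emph{state} is a triple $(X,\xi,G)$, where $\xi$ is a contact structure on
$\partial X$ and $G\colon X\to\CP^N$ is a smooth extension of its Gauss map.
The map $G$ serves only to keep track of a homological obstruction.

We say that $(X',\xi')$ \emph{refines} $(X,\xi)$ if $X'\subset X$ and the
following holds. The set $X\setminus\inte X'$, with an outer collar of
$\partial X$ added, is a strong cobordism from $\xi$ to $\xi'$, and each of its
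components meets $\partial X$. Refinement is transitive.

A family of states with a common $N$ is \emph{bounded} if the following hold
uniformly: $\partial X$ has a tubular neighbourhood of fixed radius; each
derivative of its second fundamental form, of the unit contact form $\alpha$
and of $G$ is bounded; and $|\alpha\wedge d\alpha|$ is bounded below. In
practice it is enough to bound a fixed finite number of derivatives. Smoothing
at a small fixed scale then bounds the others, and changes $(X,\xi)$ only by a
small isotopy. A state is \emph{thin} if every round $3$-sphere of radius
between $1$ and $2$ contains a point at distance at least $1/10$ from $X$.

\section{Cutting a state along a sphere}\label{sec:cut}

\begin{prop}\label{prop:cut}
Let $(X,\xi,G)$ be a state. Consider a round $3$-sphere that is transverse to
$\partial X$ and not contained in $X$, and a sufficiently narrow open spherical
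shell $U$ around it. Then there is a state $(X',\xi',G')$ that refines
$(X,\xi,G)$ and agrees with it off a compact subset of $U$, such that no path
in $X'$ joins the two components of $\R^4\setminus U$. The construction uses
only the part of the state lying in $U$.
\end{prop}

We reduce the cut to cuts along tori, which we treat first.

\subsection{A handle attached along a torus}
Let $T^2=(\R/\Z)^2$ have coordinates $(x,t)$.

\begin{lem}\label{lem:torus}
Let $\alpha$ be a contact form on $Y$ that equals $dx+\tau\,dt$ on a region
$T^2\times[-2\eta,2\eta]$. Let $F$ be a compact connected oriented surface with
one boundary component and genus at least $g(\eta)$. Attach
$F\times\R/\Z\times[-\eta,\eta]$ to the top of $([-1,0]\times Y,d(e^a\alpha))$
along $T^2\times[-\eta,\eta]$, identifying $\partial F$ with the $x$-circle.

Then the symplectic form has an extension $\omega$, and the new boundary has a
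contact structure $\xi'$ with $\omega|_{\xi'}>0$ that equals $\ker\alpha$ on
$Y\setminus(T^2\times[-2\eta,2\eta])$. The class $[\omega]$ is three times the
pull-back of the generator of $H^2(F,\partial F)$.
\end{lem}

\begin{proof}
Fix an integer $m>1/\eta$ and let $2g-2\ge m$. By (C4), the circle bundles with
Euler numbers $\pm m$ over the closed surface of genus $g$ carry contact
structures transverse to the fibres. Take polar coordinates $(r,x)$ about a
point of the base, and trivialize the bundle there by parallel transport along
the radii. The contact form becomes $dt'+k(r,x,t')\,dx$, where $k=0$ at $r=0$
and $\partial_rk>0$ for $r>0$. On an annulus $r_0\le r\le r_1$ replace $k$ by
$(1-\beta)\e r^2+\beta k$. Here $\beta(r)$ is a nondecreasing cut-off from $0$
to $1$, and $\e r^2<k$ on the annulus. The $r$-derivative stays positive.

Delete the disc $r<r_0$. Over the remaining surface $F_0$ the bundle is
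trivial, with fibre coordinate $t$. For one of the two signs we have
$t'=t+mx$ near the boundary. So $F_0\times\R/\Z$ has a contact form that is
positive on $\partial_t$ and near the boundary is proportional to
\begin{equation}\label{eq:slope}
dx+(m+\e r^2)^{-1}dt .
\end{equation}

Let $F$ be $F_0$ with a collar $\{1\le p\le2\}\times\R/\Z$ added, so that
$\partial F=\{p=1\}$. Choose an area form $\omega_F$ of total area $2$ that
equals $dp\wedge dx$ on the collar. In the symplectization put
$(p,q)=e^a(1,\tau)$, so that $e^a\alpha=p\,dx+q\,dt$. On the handle, with last
coordinate $q$, put $\omega=\omega_F+dq\wedge dt$. The two forms match. Since
$\int_F\omega_F=2$ and $\int_{\partial F}p\,dx=-1$, the class of $\omega$ is as
stated.

Round the corner at $(p,q)=(1,\eta)$. On the side $q>0$ the new boundary
consists of $F_0\times\R/\Z\times\{\eta\}$ and $T^2\times\gamma$, where
$\gamma(\sigma)=(p,q)$ runs from $(2,\eta)$ to $(1,2\eta)$ with $p'\le0\le q'$.
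On the first part use the contact structure just constructed. It is transverse
to $\ker\omega=\R\partial_t$, and $\omega$ is positive on it. On the second
part use $\alpha'=dx+c(\sigma)\,dt$, where $c>0$, $c'>0$, $c$ continues
\eqref{eq:slope} at the start, and $c=q$ near the end. Such a function exists
because $1/m<\eta$. Then
\[
\alpha'\wedge d\alpha'=c'\,dx\wedge d\sigma\wedge dt,\qquad
\alpha'\wedge\omega=(q'-cp')\,dx\wedge d\sigma\wedge dt ,
\]
and both coefficients are positive. The side $q<0$ follows by the symmetry
$(t,q)\mapsto(-t,-q)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:cut}}
Put $Y=\partial X$ and write $X\cap U=W\times(-1,1)$, where the \emph{wall} $W$
is the intersection of $X$ with the sphere. Each component of $W$ has nonempty
boundary. The components are treated separately, so assume that $W$ is
connected. Perturb the wall so that $S=\partial W$ is convex, with dividing set
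$\Gamma$. We attach handles to $Y$ inside $W\times(-1,1)$ and remove them from
$X$.

\medskip
\emph{Step 1. The wall becomes a product.}
The class $e(\xi)$ extends over $W$ as $2G^*u$, so $\chi(R_+)=\chi(R_-)$ by
(C1). This is the condition for the contact germ along $S$ to extend over $W$
as a plane field. By (C2), $W$ has a contact structure with convex boundary
divided by $\Gamma$. So (C3) applies.

Each drilling is realized by a Weinstein $1$-handle attached at two points of
$\Gamma$ and embedded along the arc. Such a handle adds a tube to the convex
surface, and the dividing set runs along the tube in two arcs. Their twisting
can be prescribed by twisting the embedding of the handle. Thus we may assume
that what remains of the wall is $R\times[0,1]$, with dividing set
$\Gamma=\partial R\times\{1/2\}$. Orient the components $\Gamma_i$ of $\Gamma$
as the boundary of $R$. We can also arrange that
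\begin{equation}\label{eq:generate}
\text{the classes $[\Gamma_i]$ generate $H_1(W)$.}
\end{equation}
Indeed, $H_1(R)\to H_1(W)$ is onto, and $H_1(R)$ is generated by simple closed
curves. Drag such a curve to $\partial R$ and open it into an arc with adjacent
endpoints. Drilling this arc splits one component of $\Gamma$ into two, one of
which is homologous to the curve. Finitely many such drillings give
\eqref{eq:generate}.

\medskip
\emph{Step 2. The wall becomes a union of solid tori.}
Choose a Liouville form $\lambda_R$ on $R$ that restricts to $d\phi$,
$\phi\in\R/\Z$, on every boundary circle. Let $Q_0=\{(s,z)\colon|z|\le1\}$
carry the Liouville form $z\,ds$. After rounding corners, the boundary of
$(R\times Q_0,\lambda_R+z\,ds)$ is an $s$-invariant contact manifold. Its
cross-section is the double of $R$, divided by $\partial R$. By (C1) we may
identify a neighbourhood of $\partial(R\times[0,1])$ with a neighbourhood of
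$\{s=0\}$ in this model, compatibly with the projections to $R$.

Let $(Q,\lambda_Q)$ be $Q_0$ with a narrow $2$-dimensional Weinstein $1$-handle
attached at the points $(0,\pm1)$. Replacing $R\times Q_0$ by $R\times Q$ is an
exact cobordism, as in \cite{Av,Kl}. The added piece is
$R\times[0,1]\times(\text{interval})$, and we embed it along the wall. Let
$c\subset Q$ be the circle formed by $\{s=0\}$ and the core of the $1$-handle.
What remains of the wall is a union of solid tori $V_i$ with cores parallel to
the $\Gamma_i$. We have $\partial V_i=\Gamma_i\times c$, with meridian $c$.

The form $\lambda_Q$ vanishes on $c$. So near each $\partial V_i$ the contact
form $d\phi+\lambda_Q$ can be written as $d\phi+p\,dx_0$, where $x_0\in\R/\Z$
runs along $c$. For a large integer $n$ put $x=n\phi+x_0$ and $t=-\phi$. Near
the parallel torus $p=1/n$ the contact form is then a positive multiple of
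$dx+\tau\,dt$, where $\tau$ is a coordinate vanishing on that torus. The
$x$-circles are meridians of $V_i$, and the $t$-circles are longitudes of class
$-\Gamma_i+nc$. We make identical choices for all $i$.

\medskip
\emph{Step 3. The cut.}
Apply Lemma \ref{lem:torus} to all these tori at once, with surfaces $F_i$. The
surface $F_i$ embeds in $D^2\times(-1,1)$ as $D^2\times\{0\}$ with trivial
tubes added, and it separates the two ends. Thickening $F_i$ and multiplying by
the $t$-circle embeds the handle in $V_i\times(-1,1)$. Let $X'$ be what is left
of $X$. It misses the $3$-manifold
\[
W^*=\Bigl(W\setminus\bigcup_iV_i\Bigr)\cup\bigcup_i(F_i\times\R/\Z),
\]
which separates the ends of $W\times(-1,1)$. So no path in $X'$ crosses $U$.

By Lemma \ref{lem:torus}, the class of $\omega$ on $\partial X'$ is dual to
$\pm3\sum_i(t_i^+-t_i^-)$, where $t_i^\pm$ are the $t$-circles on the two sides
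of the $i$th handle. On either side, each meridian bounds a copy of $F_i$ in
$\partial X'$, and $\sum_i\Gamma_i$ bounds a copy of $R$ in
$R\times\partial Q$. Hence $\omega$ is exact on $\partial X'$. By (C5) the
total cobordism $Z$ can be made strong.

\medskip
\emph{Step 4. The map $G'$.}
It suffices to make the Gauss map of $\omega$ homotopic to $G$ on $Z$, relative
to $Y$. The homotopy then extends over $X$ with support in $U$ and yields $G'$.
Since $Z$ retracts to $Y\cup W^*$, the only obstruction is a class
\[
o\in H^2(W^*,\partial W^*)\cong H_1(W^*)\cong H_1(W)\oplus\bigoplus_iH_1(F_i).
\]
This group is free because $W\subset\Sp^3$. The class $2o$ is the relative
difference of $c_1(\omega)$ and $2G^*u$.

The component of $o$ in $H_1(F_i)$ is detected by the tori $b\times\R/\Z$,
where $b$ is a loop in $F_i$. The class $c_1(\omega)$ vanishes on them, since
$\omega$ is a product form on the handle. The class $G^*u$ vanishes on them,
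since they bound in $V_i\times(-1,1)$. Thus $o\in H_1(W)$.

A relative cycle meeting $\Gamma_i$ algebraically $k$ times passes $k$ times
over $F_i$. Raising the genus of $F_i$ by one lowers $\chi(F_i)$ by two. So it
changes the value of $c_1(\omega)$ on the cycle by $\mp2k$, and does not change
that of $G^*u$. Hence $o$ changes by $\pm[\Gamma_i]$. The sign is independent
of $i$, because the same model was used for every $i$. By \eqref{eq:generate}
and $\sum_i[\Gamma_i]=0$, every class in $H_1(W)$ is a nonnegative integer
combination of the $[\Gamma_i]$. A suitable choice of genera therefore gives
$o=0$. \qed

\section{States of bounded geometry}\label{sec:bounded}

Cutting makes a state more complicated. The next proposition resets its local
geometry to absolute bounds. Property (c) will make the Cantor set tame.

\begin{prop}\label{prop:reset}
There is a bounded family $\cF$ of thin states with the following property. For
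every connected state $P$ there is a constant $C$ such that, for all small
$\delta>0$, some state $X_\delta\subset\inte P$ refines $P$ and satisfies:
\begin{enumerate}
\item[(a)] $\delta^{-1}X_\delta\in\cF$;
\item[(b)] $\diam X_\delta\ge1/C$, and $X_\delta$ is covered by $C\delta^{-2}$
balls of radius $\delta$;
\item[(c)] there are a finite smooth graph $K\subset\inte P$ and a continuous
map $\rho\colon P\setminus K\to P\setminus X_\delta$ that is the identity on
$\partial P$.
\end{enumerate}
\end{prop}

The essential point is that $\cF$ does not depend on $P$. For a surface $F$
with a metric, $D^*F$ and $S^*F$ denote the unit codisc and cocircle bundles.
If $\Theta$ is a compact connected oriented surface with boundary, then
$D^*\Theta$ is a Weinstein $1$-handlebody.

\subsection{A normal form}

\begin{lem}\label{lem:normal}
A connected state $(P,\xi,G)$ has a refinement $(X,\xi_X)$ in $\inte P$ that
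satisfies {\rm(c)} and has the following form. With reversed orientation, $X$
is obtained from some $D^*\Theta$ by attaching $(\pm1)$-handles along a
Legendrian link $\mathcal L$, and $\xi_X$ is the resulting contact structure.
\end{lem}

\begin{proof}
Take a handle decomposition of $P$ relative to $\partial P$ with no $0$-handle
and one $4$-handle. The $3$- and $4$-handles form a regular neighbourhood $H$
of a connected graph $K$. Attach the $1$-handles as Weinstein handles.

We add kinks to the $2$-handles as in \cite[\S3]{Go}. For any $k$, a $2$-handle
can be decomposed into $k$ new $1$-handles, one \emph{main} $2$-handle, and $k$
\emph{tip} $2$-handles that cancel the new $1$-handles. The main handle is
attached along the connected sum of the old attaching circle with $k$ positive
Whitehead curves, one through each new $1$-handle. In Legendrian position each
Whitehead curve has $\mathrm{tb}=1$ and rotation number $0$, so it raises the
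contact framing by two. The tip handles are attached with the contact framing.

For large $k$, the main handle becomes a $(-1)$-handle after $2k+O(1)$
stabilizations. Its core carries an integer obstruction to a homotopy between
$G$ and the Gauss map of the Weinstein form. The obstruction is bounded
independently of $k$ when the signs of the stabilizations are balanced, and it
changes by one when one sign is switched. So we can make it zero. Stabilize the
attaching circle of each tip handle once, which makes it a $(+1)$-handle.
Finally insert $l$ further Weinstein $1$-handles, each cancelled by a
$(+1)$-handle that we also call a tip handle.

Let $Z$ consist of a collar of $\partial P$, all the $1$-handles and the main
handles. This is a Weinstein cobordism with $c_1(Z)=2G^*u$. Its closed
complement $X$ is the union of $H$ and the tip handles. Now $P\setminus K$
retracts onto the union of $\partial P$, the original $1$-handles and the
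original $2$-handle cores. Whitehead curves are null-homotopic, so the boundary
of each such core contracts in $Z$. This gives (c).

The tip handles lead from $\xi_X$ to a contact structure $\xi_0$ on
$\partial H$. By (C6), $c_1(Z)$ extends over them to a class that restricts to
$e(\xi_0)$. They cancel $1$-handles, so restriction from $P\setminus\inte H$ to
$Z$ is injective on $H^2$. The extended class is therefore $2G^*u$. Since
$H^2(H)=0$, we get $e(\xi_0)=0$.

As $H^2(\partial H)$ has no torsion, $\xi_0$ differs in homotopy from the
standard structure $\xi_{\rm st}$ on $\partial H$ only by the $3$-dimensional
invariant. It contains $l$ summands $\xi_-$. For large $l$ it is therefore
homotopic to the connected sum of $\xi_{\rm st}$ with $l'\ge1$ copies of
$\xi_-$, and by (C2) it is isotopic to that sum. So $H$, with reversed
orientation and with boundary $\xi_0$, is some $D^*\Theta$ with $l'$
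$(+1)$-handles attached. By (C6), $X$ is obtained from it by attaching
$(-1)$-handles. The belt regions of the earlier handles are neighbourhoods of
Legendrian knots, so the attaching circles can be moved off them.
\end{proof}

\subsection{Proof of Proposition \ref{prop:reset}}
We stretch the handlebody $X$ of Lemma \ref{lem:normal} along a $2$-dimensional
spine. Only isotopies inside $\inte P$ are used, so refinement and (c) are
preserved.

\medskip
\emph{Step 1. Handles as cotangent bundles.}
The contact structure on $S^*F$ does not depend on the metric. In flat
coordinates it is given by $\cos\varphi\,dx+\sin\varphi\,dy$. A Legendrian
curve has a neighbourhood with contact form $dz+p\,dx$, in which the curve is
$p=z=0$. Direct substitution shows that
\begin{equation}\label{eq:blowup}
(x,y,\varphi)\longmapsto
\bigl(x-\tfrac12\sin2\varphi,\ \ p+iz=e^{\,y+\frac12\cos2\varphi+i\varphi}\bigr)
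\end{equation}
is a contactomorphism from $S^*\R^2$ onto the complement of the curve. It
commutes with translations in $x$.

We use this twice. First, $\partial D^*\Theta$ is $S^*\Theta$ with standard
neighbourhoods of the Legendrian knots $\partial\Theta$ glued in by
\eqref{eq:blowup}. We may assume that $\mathcal L$ misses these neighbourhoods.
Second, a $(\pm1)$-handle is the union of $D^*A$, where $A$ is an annulus, and
a \emph{plug} $D^2\times D^2$. The outer end of $D^*A$ is attached by
\eqref{eq:blowup}. The plug closes the inner end, and its free boundary is one
of two fixed contact solid tori, according to the sign.

\medskip
\emph{Step 2. Finitely many models.}
Generically $\mathcal L$ projects to a co-oriented front in $\Theta$ with
transverse double points and cusps. Open each cusp to a corner and call the
resulting curve $\ell$. The spine of $X$ is $\Theta$ with a disc $\Delta_i$
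attached along each component of $\ell$. Its \emph{vertices} are the double
points, the corners and the centres of the discs. Its \emph{edges} are the
remaining arcs and circles of $\ell\cup\partial\Theta$. Its \emph{faces} are
the complementary surfaces.

Call a metric on the spine \emph{admissible} if it is flat on $\Theta$ and on
the $\Delta_i$ near the edges and vertices, the edges and the circles
$\partial\Delta_i$ are geodesic, and $\ell$ makes right angles at its double
points and corners. Multiply all lengths by a large number $T$, and reinsert a
fixed model cusp within distance one of each corner. Form $D^*\Theta$ and
attach the handles as in Step 1, taking for $A$ the disc $\Delta_i$ minus the
unit disc about its centre. Along the straight parts of the front use one
translation-invariant Legendrian neighbourhood, and near the cusps use fixed
extensions of it. Round corners in the same uniform way.

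Call the result $H_T$. Its front is isotopic to the original one. So $H_T$ is
diffeomorphic to $X$ by a map that respects the spine and, by Gray's theorem,
the contact structures. It is assembled from codisc bundles of faces, two
translation-invariant \emph{edge models} (a thickened ray or tripod, times
$\R$), and finitely many \emph{vertex models}. Outside a compact set, a vertex
model consists of edge models and codisc bundles of flat sectors. This list of
models is absolute.

\medskip
\emph{Step 3. Embedding.}
Embed the models in $\R^4$ once and for all, reversing orientation. Embed each
edge model invariantly under translation, so that far from the edge its faces
are round tubes about half-planes. A vertex model cut off at a large radius is
a $4$-ball, and the cut is a thickened graph in its boundary. Identify this
ball with a round one, and continue the embedding along the cone over the
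graph, using the embedded edge models along the edges. Away from edges and
vertices, all these embeddings have the form
\[
(q,p)\longmapsto\kappa(q)+J(q)p ,
\]
where $\kappa$ embeds the face and $J(q)$ maps the cotangent plane linearly
onto a complement of the tangent plane. In a vertex model $\kappa$ is
homogeneous of degree $1$ and $J$ of degree $0$. So $d\kappa\oplus J$ is
bi-Lipschitz with an absolute constant.

The given embedding of $X$ consists of balls at the vertices, tubes along the
edges and disc bundles over the faces. Apply the disc theorem and uniqueness of
tubular neighbourhoods to these in turn. Up to isotopy in $\inte P$, the
embedding is then given by the following data:
\begin{itemize}
\item at each vertex, an isometric copy of a small piece of the model cone;
\item for each edge, a smooth curve with an orthonormal normal frame, along
which the adjacent faces are ruled as in the edge model;
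\item for each face, smooth maps $\kappa$ and $J$ extending those already
specified.
\end{itemize}
The admissible metric is still at our disposal. Give the edges their Euclidean
lengths. On each face interpolate between the prescribed flat metric, near the
edges and vertices, and the metric induced by $\kappa$. Away from the edges and
vertices, deform $J$ by orthogonal projection and polar decomposition to an
isometry onto the normal plane. Now $d\kappa\oplus J$ is everywhere
bi-Lipschitz with an absolute constant.

Define $e_T\colon H_T\to\R^4$ as follows. Near a vertex use the model embedding
scaled by $1/T$. Near an edge do the same in the tubular coordinates given by
the frame. Over the faces use $\kappa(q)+T^{-1}J(q)p$. These formulas agree on
overlaps. For large $T$ they give an embedding isotopic to the original one.

The data $\kappa$ and $J$, the curves and the frames do not depend on $T$. So
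as $T\to\infty$, the parts of $T\,e_T(H_T)$ in balls of any fixed radius
subconverge smoothly, after translation and together with their contact
structures. Each nonempty limit is part of an isometric copy of an embedded
model, or of a linear image of $D^*\R^2$ with absolutely bounded distortion.
Hence for large $T$ the pairs $(T\,e_T(H_T),\xi)$ obey absolute bounds.

\medskip
\emph{Step 4. The map $G$.}
The almost complex structure of a cotangent bundle gives each $D^*F$ a
spin$^c$ structure extending that of the contact structure on $S^*F$. It
extends invariantly over the edge models. Indeed, the cross-section of an edge
model is a $3$-ball, and the obstruction is the value of $c_1$ on its boundary.
That boundary consists of cotangent discs and a convex disc or pair of pants.
Relative to the tangent framings of the Legendrian fibre circles, the cotangent
discs contribute zero because they are Lagrangian. The convex part contributes
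$\chi(R_+)-\chi(R_-)=1-1=0$. There is no obstruction on the $4$-balls at the
vertices. Fix one extension on each model.

Comparison with the spin structure of $\R^4$ now gives a line bundle on
$T\,e_T(H_T)$ with absolutely bounded local data. On the boundary it is
identified with the pull-back of the hyperplane bundle by the Gauss map, so it
has two sections there without common zero. Extend them inwards with cut-offs.
Add sections supported in small interior balls until there is no common zero,
and sum those with disjoint supports, so that their number is absolutely
bounded. Together the sections define the required map into $\CP^N$, with $N$
and all bounds absolute.

Each limit in Step 3 lies within bounded distance of a plane or of one of
finitely many $2$-dimensional cones. So there is an absolute $T_0$ such that,
with $\delta=T_0/T$ and $X_\delta=e_T(H_T)$, the states $\delta^{-1}X_\delta$
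are thin for large $T$. This proves (a). Finally, $X_\delta$ is within
Hausdorff distance $O(\delta)$ of a fixed piecewise smooth $2$-dimensional
polyhedron, which gives (b). \qed

\section{A self-similar Cantor set}\label{sec:cantor}

\begin{lem}\label{lem:list}
There are finitely many connected states $P_1,\dots,P_J$ and a constant $C_0$
such that every $X\in\cF$ has a refinement $X'$ with the following properties.
Every point of $X$ is within distance $C_0$ of $X'$. An ambient isotopy
supported within distance $1$ of $X'$ carries each component of $X'$, with its
contact structure, to a translate of some $P_j$.
\end{lem}

\begin{proof}
The balls $B(v,1)$, $v\in\frac12\Z^4$, cover $\R^4$. Colour the centres by
their residues modulo $7\Z^4$, so that the balls $B(v,3)$ of one colour are
disjoint. We treat the colours in turn. For every $v$ of the current colour we
apply Proposition \ref{prop:cut} to a sphere about $v$ of radius between $1$
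and $2$. Thinness ensures that this sphere is not contained in the state.

We claim that the cuts of one colour can be chosen to take a bounded family of
thin states to another one. The restrictions of the states to the balls
$B(v,3)$, translated to the origin, have compact closure in the smooth
topology. For each element of the closure choose one cut, which is possible
because the construction is local. By Gray's theorem, any nearby element is, on
$\overline B(0,5/2)$, the image of the given one under an embedding close to
the identity that preserves the contact structure. Transport the cut by this
embedding, and adjust $G'$ by a small homotopy. Finitely many such
neighbourhoods cover the closure. So only finitely many cuts are used, and they
are transported by maps with uniform bounds. Thinness passes to subsets. This
proves the claim.

After the cut at $v$, every component meeting $B(v,1)$ lies in $B(v,2)$, and
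later cuts preserve this. So the components of the final state $X'$ have
diameter at most $4$. They form a bounded family, and distinct components are a
definite distance apart. By compactness and Gray's theorem, they fall into
finitely many classes up to translation and small isotopy. Each colour leaves a
point within distance $4$ of every point it removes, which gives $C_0$.
\end{proof}

Add to the list the closed unit ball $P_0$, with the contact structure induced
by viewing $\Sp^4\setminus\inte P_0$ as a standard symplectic ball. It is a
state because $\pi_3(\CP^N)=0$. Apply Proposition \ref{prop:reset} to each of
$P_0,\dots,P_J$ with one small $\delta$. Apply Lemma \ref{lem:list} to
$\delta^{-1}X_\delta$, and scale back. The list now reproduces itself.

\begin{prop}\label{prop:system}
There is a constant $C$ such that, for all small $\delta$, each $\inte P_j$
contains disjoint \emph{children}, each a translate of some $\delta P_i$, with
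the following properties.
\begin{enumerate}
\item There are at least $2$ and at most $C\delta^{-2}$ children.
\item Their union refines $P_j$.
\item There are a finite smooth graph $K_j\subset\inte P_j$ and a continuous
map $\rho_j\colon P_j\setminus K_j\to P_j$ that is the identity on
$\partial P_j$ and whose image misses the children.
\end{enumerate}
\end{prop}

\begin{proof}
The children have diameter $O(\delta)$ and are $O(\delta)$-dense in $X_\delta$,
whose diameter is bounded below. So there are at least two. They have volume
comparable to $\delta^4$ and lie within distance $\delta$ of $X_\delta$, so the
upper bound follows from Proposition \ref{prop:reset}(b). Property (2) holds by
transitivity, and (3) follows from Proposition \ref{prop:reset}(c).
\end{proof}

Start from $P_0$ and iterate. The \emph{pieces} of generation $k$ are disjoint
sets $P_w=S_w(P_{j(w)})$, indexed by words $w$ of length $k$, where $S_w$ is a
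homothety of ratio $\delta^k$. Put
\[
\cC=\bigcap_k\bigcup_{|w|=k}P_w,\qquad
Z_k=\Sp^4\setminus\bigcup_{|w|=k}\inte P_w .
\]
Then $\cC$ is a self-similar Cantor set of dimension at most
$\log(C\delta^{-2})/\log(1/\delta)$. This is less than $2+\e$ for small
$\delta$, which we now fix. By (2), each $Z_k$ is a connected symplectic
manifold with convex contact boundary. Each piece is connected and has
connected complement, so its boundary is connected. We discard those $P_j$ that
never occur.

\section{Quasispheres do not separate the Cantor set}\label{sec:gauge}

\begin{prop}\label{prop:nosep}
If $\Psi$ is a quasiconformal homeomorphism of $\Sp^4$ and $\Psi(\Sp^3)$ misses
$\cC$, then $\cC$ lies on one side of $\Psi(\Sp^3)$.
\end{prop}

The proof is Donaldson's connected sum argument \cite[\S9.3]{DK}, with a
quasiconformal neck. As in \cite{DS}, it relies on the conformal invariance of
the relevant norms. Since we need only weak limits on the neck, we can give the
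argument directly.

\begin{proof}
Suppose that both sides meet $\cC$. Choose a closed round shell $\mathcal A$
about $\Sp^3$, and $k$, with $\Psi(\mathcal A)\subset\inte Z_k$. There are
pieces of generation $k$ on both sides of $\Psi(\mathcal A)$.

\medskip
\emph{Step 1. Closed manifolds.}
Close each boundary component of $Z_k$ with Eliashberg's symplectic cap
\cite{El2}. The cap consists of $2$-handles and a Lefschetz fibration over a
disc, whose fibre we take to have genus at least two. Take its fibre sum with
two copies of a Lefschetz fibration over $\Sp^2$ whose vanishing cycles kill
the fundamental group of the fibre. The cap is then simply connected, and it
contains a surface of genus $2$ and self-intersection $2$ \cite[\S4]{Si}. Blow
up one point in a cap on each side, and let $w$ be dual to the sum of the two
exceptional spheres.

We obtain a closed symplectic manifold $M$ with $b^+>1$. It is simply connected
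by van Kampen's theorem, since $\pi_1(Z_k)$ is normally generated by the groups
of its boundary components.

For $i=1,2$ let $M_i$ be the \emph{smooth} manifold obtained from $\Sp^4$ by
replacing only the pieces on side $i$ with their caps. Topologically
$M=M_1\#M_2$. So each $M_i$ is simply connected, $b_i^+=b^+(M_i)\ge1$, and
$b^+(M)=b_1^++b_2^+$. Let $O_i$ and $E_i\subset O_i$ be the components of
$M\setminus\Psi(\Sp^3)$ and of $M\setminus\Psi(\mathcal A)$ on side $i$.
Conjugating a radial map by $\Psi$ gives a locally quasiconformal homeomorphism
\[
\Phi_i\colon O_i\to M_i\setminus\{p_i\}
\]
that is the identity on $E_i$. Also $H_2(E_i)=H_2(M_i)$, and
$H_2(M)=H_2(E_1)\oplus H_2(E_2)$.

\medskip
\emph{Step 2. A sequence of instantons.}
By Theorem \ref{thm:sivek} and multilinearity, $D^w_M(F_1,\dots,F_d)\ne0$ for
some smooth surfaces $F_l$, of which $d_i$ lie in $E_i$ and $d_1+d_2=d$. Give
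them closed tubular neighbourhoods $\nu_l\subset E_1\cup E_2$ with no triple
intersections. The relevant $SO(3)$-bundle has $w_2\equiv w$ and charge
$\kappa=-p_1/4$, where
\begin{equation}\label{eq:dim}
2d=8\kappa-3(1+b_1^++b_2^+).
\end{equation}

Fix generic metrics $g^i$ on $M_i$. The class $w$ is nonzero modulo $2$ on the
simply connected manifold $M_i$, and $b_i^+\ge1$. So all anti-self-dual
connections on $M_i$ with this $w_2$ are irreducible and regular, and they
remain irreducible on open subsets \cite[\S4.3]{DK}. As in \cite[\S9.2]{DK},
represent the $\mu$-classes of the $F_l$ by codimension-two subsets $V_l$,
defined by restriction of connections to $\nu_l$. Choose them so that all their
intersections are transverse to all these moduli spaces.

Let $g$ be a measurable metric on $O_1\cup O_2$ that is conformal to
$\Phi_i^*g^i$ on $O_i$, equal to $g^i$ on $E_i$, and locally bounded above and
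below. Choose generic smooth metrics $g_n$ on $M$ converging to $g$ almost
everywhere on $O_1\cup O_2$, with locally uniform two-sided bounds there, and
smoothly on compact subsets of $E_1\cup E_2$. Since the invariant is nonzero,
there is a $g_n$-anti-self-dual connection $A_n\in V_1\cap\dots\cap V_d$ for
each $n$. Its energy is $8\pi^2\kappa$.

\medskip
\emph{Step 3. The limit.}
Apply Uhlenbeck's gauge fixing with respect to a fixed smooth metric, as in
\cite{Se}. Along a subsequence, and off a discrete subset of $O_1\cup O_2$, the
local connection forms converge weakly in $W^{1,2}$. The transition functions
converge weakly in $W^{1,4}$, and the curvatures weakly in $L^2$. The Hodge
operators converge boundedly almost everywhere. So the limit $A$ is
anti-self-dual for $g$, and the energy is lower semicontinuous.

On $E_i$ the usual compactness theorem \cite[\S4.4]{DK} applies. There the
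convergence is smooth off $m_i$ points, each of which absorbs energy at least
$8\pi^2$.

Transfer $A$ to $M_i$ by $\Phi_i$. Quasiconformal maps in dimension four act
boundedly on $L^4$ one-forms and $L^2$ two-forms. They commute with $d$ on such
forms and preserve $W^{1,4}_{\rm loc}$, by approximation. So the transferred
connection forms are locally in $L^4$, and their curvature is in $L^2$ and is
anti-self-dual for $g^i$. The energy is unchanged, by conformal invariance.

On a small ball, mollify such a form. The curvatures of the mollifications
converge in $L^2$. Put the mollifications in Uhlenbeck's gauge and take a weak
limit. This gives a $W^{1,4}$ gauge transformation to a small $W^{1,2}$ Coulomb
connection, which is anti-self-dual and hence smooth. The transition functions
between these gauges satisfy $du=uA-A'u$ with $A$ and $A'$ smooth, so they are
smooth too. Apply Uhlenbeck's removable singularity theorem first to the
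discrete set and then to $p_i$. We obtain a smooth anti-self-dual connection
$A^i$ on $M_i$. Its $w_2$ is the restriction of $w$, since this can be checked
on $E_i$ minus finitely many points. The charges $\kappa_i$ satisfy
\begin{equation}\label{eq:energy}
\kappa_1+\kappa_2+m_1+m_2\le\kappa .
\end{equation}

\medskip
\emph{Step 4. Counting dimensions.}
Each of the $m_i$ points lies in at most two of the $\nu_l$. So $A^i$ lies in
at least $d_i-2m_i$ of the $V_l$, and transversality gives
\[
8\kappa_i-3(1+b_i^+)\ge2(d_i-2m_i).
\]
Add the two inequalities and use \eqref{eq:dim} and \eqref{eq:energy}. With
$m=m_1+m_2$ we get $2d-3-8m\ge2d-4m$, a contradiction.
\end{proof}

\section{A bi-Lipschitz sphere through the Cantor set}\label{sec:sphere}

In the next statement distances are spherical.

\begin{prop}\label{prop:ball}
Let $P$ be a piece and $V$ a neighbourhood of $P$. There are a smooth convex
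body $E\subset\R^4$, a Cantor set $\Lambda\subset\partial E$ defined by nested
families of disjoint round balls, and a homeomorphism $h$ of $\Sp^4$ such that:
\begin{enumerate}
\item $h(\Lambda)=\cC\cap P$ and $h(E)\subset V$;
\item $h$ is a smooth embedding on $E\setminus\Lambda$;
\item $\dist(h(x),h(y))$ is uniformly comparable to $\dist(x,y)$ for
$x\in\Sp^4$ and $y\in E$;
\item $h$ is solid on $\Sp^4\setminus E$.
\end{enumerate}
\end{prop}

We first deduce the main theorems.

\begin{proof}[Proof of Theorem \ref{thm:cantor}]
Proposition \ref{prop:ball} with $P=P_0$ shows that $\cC$ is tame. The
dimension was estimated in Section \ref{sec:cantor}, and the last assertion is
Proposition \ref{prop:nosep}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $P$ be a piece of the first generation, and let $V$ be a neighbourhood of
$P$ that misses the other pieces of that generation. Take $E$ and $h$ from
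Proposition \ref{prop:ball}, and put $\Omega=\Sp^4\setminus h(E)$. The nonempty
compact set $\cC\setminus P$ lies in $\Omega$, while $\cC\cap P$ lies on
$\partial\Omega$.

Suppose that $\Phi\colon\B^4\to\Omega$ is a locally quasiconformal
homeomorphism. For $r$ close to $1$ we have
$\cC\setminus P\subset\Phi(B(0,r))$. By Theorem \ref{thm:schoenflies},
$\Phi(\partial B(0,r))$ is a quasisphere. It misses $\cC$ and separates it,
contrary to Proposition \ref{prop:nosep}. This proves (iii).

Precompose $h$ with a diffeomorphism of $\Sp^4$ taking $\Sp^4\setminus\B^4$ to
$E$, and postcompose with a rotation so that $h(\infty)=\infty$. Then (4) gives
(ii). Property (3), applied to $(x,y)$, $(x,\infty)$ and $(y,\infty)$, gives
(i) in the Euclidean metric. The last assertion follows from (1)--(3).
\end{proof}

It remains to prove Proposition \ref{prop:ball}. After a similarity, $P$ is one
of the $P_j$. From now on words index the descendants of that piece.

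\subsection{The ball}
Let $\mathbb D=\{x\in\overline{\B^4}\colon x_4\le0\}$. For each $j$, assign to
the children of $P_j$ maps $T_i(x)=a_i+\delta x$, with $a_i\in\R^3\times\{0\}$,
so that the balls $T_i(\overline{\B^4})$ are disjoint and lie in $B(0,1/4)$.
There are at most $C\delta^{-2}$ children, so this is possible if $\delta$ was
chosen small. Compositions give maps $T_w$, and a Cantor set $\Lambda_j$
defined by the balls $T_w(\overline{\B^4})$.

For each $j$ choose an orientation-preserving smooth embedding $\iota_j$ of a
neighbourhood of the hemisphere $\mathbb D\cap\Sp^3$. It should send $\Sp^3$
into $\partial P_j$ and the inner side into $P_j$. The \emph{block} of type $j$
is the closure of $\mathbb D\setminus\bigcup_iT_i(\mathbb D)$. It is a
thickened tree with hemispheres as its ends. The complement of the children in
$P_j$ is connected. So the block has a smooth embedding $f_j$ into the closure
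of that complement which equals $\iota_j$ near the outer hemisphere, equals
$S_i\iota_{j(i)}T_i^{-1}$ near the $i$th inner one, and meets the boundary
nowhere else.

Put $f=S_wf_{j(w)}T_w^{-1}$ on the image under $T_w$ of the block of type
$j(w)$. Extend $f$ to $\Lambda=\Lambda_j$ by continuity. This is an embedding
of $\mathbb D$ with $f(\Lambda)=\cC\cap P$. Using $\iota_j$, extend it to a
slightly larger smooth convex body $E\subset\{x_4\le0\}$, so that
$D=f(E)\subset V$.

\subsection{Topological flatness}
We verify the hypothesis of Theorem \ref{thm:quinn} for $\partial D$. Only
loops outside $D$ near a point $x\in f(\Lambda)$ need attention. Take a small
piece $P_w\ni x$ and a round ball $V'\subset\inte P_w$ about $x$. Let $\gamma$
be a loop in $V'\setminus D$. Choose $k$ so large that the pieces of generation
$k$ in $P_w$ miss $\gamma$.

The loop bounds a singular disc in $V'$. By general position the disc misses
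the copies of the graphs $K_j$ in these pieces. Apply the copies of the maps
$\rho_j$ of Proposition \ref{prop:system}. We get a disc bounded by $\gamma$ in
the complement, within $P_w$, of the pieces of generation $k+1$. The ball $D$
meets this complement in a regular neighbourhood of a properly embedded tree.
By general position again, the disc can be pushed off $D$. So $\gamma$
contracts in $P_w\setminus D$.

Hence $f$ extends to a homeomorphism $h_0$ of $\Sp^4$. This holds for every
type $j$.

\subsection{A self-similar extension}
Let $Q_r=\{(x',x_4)\colon|x'|\le r,\ 0\le x_4\le r\}$. By flatness, for each
type $j$ the restriction of $f$ to the base of $Q_{3/4}$ extends to an outer
collar $c_j\colon Q_{3/4}\to\inte P_j$. The set $c_j(Q_{1/2})$ is a
neighbourhood of $f(\Lambda_j)$ in the closed exterior of the ball. So there is
one $k$ such that, for all $j$ and all words $v$ of length $k$, the maps
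\[
c_j^{-1}S_vc_{j(v)}T_v^{-1}\colon T_v(Q_{3/4})\to Q_{1/2}
\]
are defined and avoid the top and sides of $Q_{1/2}$. For fixed $j$ they have
disjoint images, and they are the identity on the bases. By uniqueness of
collars \cite[Essay I, Appendix A]{KS}, some homeomorphism $\psi_j$ of
$Q_{1/2}$ is the identity on the boundary and agrees with these maps on the
boxes $T_v(Q_{1/2})$.

Enlarging $k$ beforehand, we can modify $h_0$ in the same way so that it equals
$S_vc_{j(v)}T_v^{-1}$ on $T_v(Q_{1/2})$ for $|v|=k$. Now, for $|w|=k,2k,\dots$
in turn, redefine the map on $T_w(Q_{1/2})$ to be
$S_wc_{j(w)}\psi_{j(w)}T_w^{-1}$. These changes are supported in nested boxes
whose diameters, and the diameters of whose images, tend to zero. So they
converge to a homeomorphism $h_1$ of $\Sp^4$ that extends $f$.

Next we make the map regular along $\partial E\setminus\Lambda$. Choose narrow
smooth outer collars $a$ of $\partial E\setminus\Lambda$ and $a'$ of its image,
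both parametrized by $(\partial E\setminus\Lambda)\times[0,1]$. Choose them
block by block, compatibly with the maps $T_w$ and $S_w$. Let $\mu$ send
$a(x,t)$ to $a(x,(1+t)/2)$ and fix the rest of the closed exterior. Define
$\mu'$ from $a'$ in the same way. Let $h$ be $f$ on $E$, $a'a^{-1}$ on the half
collar $t\le1/2$, and $\mu'h_1\mu^{-1}$ elsewhere. Then $h$ is a homeomorphism
satisfying (1) and (2), and it is locally bi-Lipschitz near every point of
$E\setminus\Lambda$. Moreover
\begin{equation}\label{eq:selfsim}
h\circ T_w=S_w\circ h^{j(w)}\quad\text{on }\overline B(0,1/3),
\qquad|w|\in\{k,2k,\dots\},
\end{equation}
where the embedding $h^j$ depends only on the type $j$.

Given distinct points $x$ and $y$, take the longest such word $w$ with
$x,y\in T_w(\overline B(0,1/3))$ and rescale by \eqref{eq:selfsim}. If there is
no such word, do not rescale. The similarities $S_w$ and $T_w$ have the same
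ratio. After rescaling, the map is one of finitely many embeddings of compact
sets. By the maximality of $w$, the two points are not both within a fixed
small distance of any one point of the Cantor set. So one of three cases
occurs.
\begin{itemize}
\item The points are a definite distance apart. Then so are their images.
\item They are close to one point of a fixed compact subset of
$E\setminus\Lambda$. There the map is bi-Lipschitz.
\item They are a definite distance from $E$. There the map and its inverse are
uniformly continuous.
\end{itemize}
If $y\in E$, only the first two cases occur, which gives (3). In particular,
$\dist(h(x),D)$ is comparable to $\dist(x,E)$. For $x\notin E$, the three cases
also show that $\dist(x,y)/\dist(x,E)$ is small if and only if
$\dist(h(x),h(y))/\dist(h(x),D)$ is small, uniformly in $x$ and $y$. This is
(4), and Proposition \ref{prop:ball} is proved. \qed

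\end{document}
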